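# Classical Heisenberg models on trees: a capacity criterion and the Pemantle–Steif conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $N\ge2$, the spin $O(N)$ model with bounded ferromagnetic couplings on a locally finite tree has more than one Gibbs measure if and only if an explicit nonlinear capacity of the tree is positive. This proves the 1999 conjecture of Pemantle and Steif that ordinary and robust phase transitions coincide for Heisenberg models. It also decides the critical case. As an application, we find the exact critical temperature on sparse Erdős–Rényi graphs. The main new tool is a sharp nonlinear contraction inequality for the kernel $e^{J\sigma\cdot\tau}$.

## 1. Introduction

Fix $N\ge2$. Let $S$ be the unit sphere of $\mathbb R^N$, with uniform probability measure $d\sigma$. On a finite graph with couplings $J_{uv}>0$ and fields $H_v\in\mathbb R^N$, the $O(N)$ model is the probability measure proportional to
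$$\exp\Big(\sum_{uv}J_{uv}\,\sigma_u\cdot\sigma_v+\sum_vH_v\cdot\sigma_v\Big)\prod_v d\sigma_v .$$
Expectations are written $\langle\cdot\rangle$. The case $N=2$ is the XY model, and $N=3$ is the classical Heisenberg model. Put
$$Z(r)=\int_S e^{r\tau^1}d\tau,\qquad \rho(r)=\frac{Z'(r)}{Z(r)}=\frac{I_{N/2}(r)}{I_{N/2-1}(r)} .$$

Let $T$ be a locally finite tree with root $o$. Write $v\to w$ if $w$ is a child of $v$. Let $J_w$ be the coupling on that edge, and set $\rho_w=\rho(J_w)$.

A *cutset* $\Pi$ is a finite set of non-root vertices, none an ancestor of another, that meets every infinite ray from $o$. Level $n$ of the tree is denoted $\Pi_n$. The branching number is
$$\operatorname{br}(T)=\inf\Big\{\lambda>0:\ \inf_\Pi\sum_{v\in\Pi}\lambda^{-|v|}=0\Big\}.$$

The *plus* boundary condition sets all spins on $\Pi$ equal to a fixed $\omega\in S$. Suppose we also multiply the couplings of the edges entering $\Pi$ by $t\in(0,1]$. There is a *robust phase transition* if, for each such $t$, the supremum distance between the density of $\sigma_o$ and the constant $1$ is bounded away from zero over all $\Pi$.

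### Previous results

For the Ising model, Lyons [10] found the critical temperature of every tree. Pemantle and Peres [14] decided the critical case by a capacity criterion.

For $N\ge2$, bounded degree and constant coupling $J$, Pemantle and Steif [15] proved the following.

- There is a robust phase transition if $\operatorname{br}(T)\rho(J)>1$, and none if $\operatorname{br}(T)\rho(J)<1$.
- The Gibbs measure is unique if $\operatorname{br}(T)=1$.
- For $N=2$, the plus boundary condition detects non-uniqueness.

They asked whether the last statement holds for all $N$, and they made the following conjecture.

> **Conjecture** [15, Conjecture 1.9]. If $\operatorname{br}(T)\rho(J)<1$, the Gibbs measure is unique.

Linearizing at the uniform distribution cannot prove this. The analogous statement fails for Potts models with at least three states [15], and for some generalized clock models (Külske and Schriever [8]).

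General high-temperature results for all $N$, such as those of Aizenman and Simon [1] and Bauerschmidt and Bodineau [4], require mean-field or spectral conditions. These stop short of the conjectured threshold. Recently Miao [13] gave a fast sampler for the zero-field XY model on graphs of maximum degree $\Delta\ge8$, up to the robust tree threshold. On sparse random graphs, the cavity method predicts the same Bessel-function threshold (see, for example, [12, Appendix A]).

I know of no earlier proof of the conjecture. For $N=2$, the Ginibre and Lieb–Rivasseau correlation inequalities suggest a route to it. Those inequalities are not available for general $N$, and we do not use them.

### New results

A *unit flow* on an infinite tree is a function $\theta\ge0$ on the vertices with $\theta(o)=1$ and $\theta(v)=\sum_{v\to w}\theta(w)$. Define
$$R_v=\prod_{o<w\le v}\rho_w^{-1},\qquad 
\operatorname{Cap}(T)=\Big(\inf_\theta\sum_{v\ne o}R_v^2\,\theta(v)^3\Big)^{-1/2},\tag{1}$$
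where the product runs along the path from $o$ to $v$. This is the $\frac32$-capacity of [3], called the $L^3$-capacity in [14], with $\rho$ in place of $\tanh$.

**Theorem 1.** Let $T$ be any infinite, locally finite tree, and let $0<J_w\le\bar J<\infty$. The following are equivalent.

1. There is more than one Gibbs measure in zero field.
2. With the plus boundary condition on $\Pi_n$, $\liminf_n\langle\sigma_o\cdot\omega\rangle>0$.
3. There is a robust phase transition.
4. $\operatorname{Cap}(T)>0$.

For constant $J$, these hold if $\operatorname{br}(T)\rho(J)>1$ and fail if $\operatorname{br}(T)\rho(J)<1$. In particular, the Pemantle–Steif conjecture is true for every $N\ge2$.

Theorem 1 follows from a finite-volume estimate with arbitrary fields. Set
$$g(x)=\frac{x}{\sqrt{1+x^2}},\qquad g(\infty)=1 .$$
This function is increasing and concave on $[0,\infty)$.

**Theorem 2.** Consider a finite tree with couplings $J_w\le\bar J$ and fields $H_v$. Define, starting from the leaves,
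$$c_v=|H_v|+\sum_{v\to w}\rho_w\,g(c_w).\tag{2}$$
There is a constant $C=C(N,\bar J)$ such that
$$|\langle\sigma_o\rangle|\le C\tanh c_o .$$
If $H_v=|H_v|\,\omega$ for all $v$, then also
$$N\langle\sigma_o\cdot\omega\rangle\ \ge\ m_{\rm Is}\ \ge\ \tanh c_o .$$
Here $m_{\rm Is}$ is the root magnetization of the Ising model with couplings $\operatorname{artanh}\rho_w$ and fields $|H_v|$.

Call a sequence of finite graphs $G_n=(V_n,E_n)$ *locally Galton–Watson with mean $\nu<\infty$* if the following holds for each $r$. The subgraph induced by the vertices within distance $r$ of a uniform edge converges in law to two i.i.d. Galton–Watson trees of mean offspring $\nu$, cut at depth $r$ and joined at their roots by that edge. This holds in probability for $G(n,\nu/n)$, and for random $\Delta$-regular graphs with $\nu=\Delta-1$.

Let $Z_G(J)$ be the zero-field partition function with constant coupling $J$.

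**Theorem 3.**

(a) Let $G_n$ be locally Galton–Watson with mean $\nu$, and put
$$\psi_n(J)=|E_n|^{-1}\log Z_{G_n}(J)-\log Z(J).$$
If $\nu\rho(J)\le1$, then $\psi_n(J)\to0$. If $\nu\rho(J)>1$, then $\liminf_n\psi_n(J)\ge\eta$, where $\eta>0$ depends only on $N$, $J$ and the offspring law.

(b) On $G(n,\nu/n)$, let $M_n=\langle|n^{-1}\sum_v\sigma_v|^2\rangle$. If $\nu\rho(J)\le1$, then $M_n\to0$ in probability. If $\nu\rho(J)>1$, there is $c>0$ with $\mathbb P(M_n\ge c)\to1$.

### Method

We follow the strategy of Ayuso Ventura and Berger [3] for the Ising model in a sparse field, which builds on [10, 14]. The influence of the fields on the root is reduced to a scalar concave recursion. That recursion computes a $\frac32$-capacity, and branches leading to no field contribute nothing.

The obstacle for vector spins is that the recursion acts on functions on $S$, and arbitrary boundary conditions leave these functions with no symmetry. We replace the Ising log-likelihood ratio by $[\log f]$, where
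$$[u]=\sup_{x\ne y\in S}\frac{|u(x)-u(y)|}{|x-y|}$$
and $|x-y|$ is the *Euclidean* distance. This quantity is subadditive when functions $f$ are multiplied. Its behaviour under the edge operator
$$K_Jf(\sigma)=Z(J)^{-1}\int_Se^{J\sigma\cdot\tau}f(\tau)\,d\tau$$
is our main estimate.

**Theorem 4.** There is $\kappa=\kappa(N,\bar J)\in(0,1]$ such that, for $0<J\le\bar J$ and every positive $f$ with $[\log f]\le h<\infty$,
$$[\log K_Jf]\le\frac{\rho(J)\,h}{\sqrt{1+\kappa h^2}} .$$

The factor $\rho(J)$ is optimal, since $K_J(1+\varepsilon\,\sigma\cdot\omega)=1+\varepsilon\rho(J)\,\sigma\cdot\omega$.

The proof is a two-point maximum principle, in the spirit of mirror coupling [9] and of Andrews and Clutterbuck [2]. We extend $\log K_Jf$ from the sphere to $\mathbb R^N$ and allow mirrors that do not pass through the origin. With this extra freedom there is an explicit barrier.

## 2. Two preliminary lemmas

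Put $q(r)=\rho(r)/r$. The following facts are classical. We include a proof for completeness.

**Lemma 5.** We have $\rho'>0$ on $[0,\infty)$, $\rho''<0$ on $(0,\infty)$, and $\rho(r)\to1$ as $r\to\infty$. The function $q$ is smooth, even and positive, with $q(0)=1/N$. The function $q'(r)/r$ extends to a continuous, strictly negative function on $[0,\infty)$.

*Proof.* The numbers $\rho(r)$ and $\rho'(r)$ are the mean and variance of $\tau^1$ under the density $e^{r\tau^1}/Z(r)$. Hence $\rho'>0$ and $\rho\to1$. Taylor expansion gives
$$q(r)=\frac1N-\frac{r^2}{N^2(N+2)}+O(r^4),$$
so $\rho''<0$ for small $r>0$.

The function $X\mapsto Z(|X|)=\int e^{X\cdot\tau}d\tau$ equals its own Laplacian. Therefore
$$\rho'=1-\rho^2-(N-1)q .$$
Suppose $\rho''$ has a first positive zero. At that point, differentiating gives $(N-1)q'=-2\rho\rho'$. Also $rq''+2q'=\rho''=0$, so $(N-1)q''=4q\rho'$. Differentiating again gives $\rho'''=-2(\rho')^2-4q\rho'<0$. This is impossible at the first zero of a negative function.

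Finally, strict concavity gives $q'=(r\rho'-\rho)/r^2<0$ for $r>0$. The expansion covers $r=0$. ∎

Fix $\omega\in S$. Write $P\in\mathbb R^N$ as $P=b\omega+z$ with $z\perp\omega$. In this section and the next, $q$ and $\rho'$ are evaluated at $|P|$ unless an argument is shown. Define the operators
$$D=P\cdot\nabla_P,\qquad L=\Delta_P+2qD .$$
The function $\ell(P)=\log Z(|P|)$ satisfies $\nabla\ell=qP$ and $\Delta\ell+|\nabla\ell|^2=1$. Differentiating the last equation in the direction $\omega$ gives the first identity below. The second follows from $\rho=rq$.
$$L(bq)=0,\qquad D(bq)=b\rho' .\tag{3}$$

**Lemma 6.** Let $R_0=\sqrt{\bar J^2+1}$. There is $B=B(N,\bar J)>0$ such that the $C^2$ function
$$\varphi(P)=(R_0^2-|P|^2)_+^3\,e^{B|z|^2}$$
satisfies $L(b\varphi)\ge-8B^2|z|^2\,b\varphi$ on $\{b>0\}$.

*Proof.* Both sides vanish when $|P|\ge R_0$. Otherwise let $r=|P|$ and $s=R_0^2-r^2>0$. Then
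$$\begin{aligned}
\frac{L(b\varphi)}{b\varphi}
&=\Delta\log\varphi+|\nabla\log\varphi|^2+\frac2b\,\partial_b\log\varphi+2q(1+D\log\varphi)\\
&=\frac{24r^2}{s^2}-\frac{6N+12+12qr^2}{s}-\frac{24B|z|^2}{s}+4B^2|z|^2+2B(N-1)+2q(1+2B|z|^2).
\end{aligned}$$
Drop the last term. Use $qr^2\le R_0$ and $24B|z|^2/s\le12r^2/s^2+12B^2|z|^2$. This gives
$$\frac{L(b\varphi)}{b\varphi}\ge\Big(\frac{12R_0^2}{s^2}-\frac{6N+24+12R_0}{s}\Big)+2B(N-1)-8B^2|z|^2 .$$
The bracket is bounded below on $s>0$, independently of $B$. Since $N\ge2$, a large $B$ works. ∎

## 3. Proof of Theorem 4

Let $u=\log f$. We may assume $h>0$. Define
$$\Lambda(X)=\log\int_Se^{X\cdot\tau+u(\tau)}\,d\tau,\qquad X\in\mathbb R^N .$$
Then $\log K_Jf(x)=\Lambda(Jx)-\log Z(J)$. Since $|\tau|=1$,
$$|\nabla\Lambda|\le1,\qquad \Delta\Lambda+|\nabla\Lambda|^2=1 .\tag{4}$$

Put $h_1=2/q(\bar J)$. By (4) and Lemma 5,
$$[\log K_Jf]\le J=\rho(J)/q(J)\le\rho(J)h_1/2 .$$
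This proves the theorem for $h\ge h_1$, provided $\kappa\le3/h_1^2$. From now on let $0<h\le h_1$.

### The two-point function and the barrier

Consider triples $(a,\omega,P)$ with $a\ge0$, $\omega\in S$, $P\in\mathbb R^N$ and $b=P\cdot\omega\ge0$. As before, $z=P-b\omega$. The points
$$X=(a+b)\omega+z,\qquad Y=(a-b)\omega+z$$
are mirror images in the hyperplane $\{x\cdot\omega=a\}$. Set
$$F(a,\omega,P)=\Lambda(X)-\Lambda(Y).$$

By Lemma 5 and the formula for $\varphi$, there are $c_0,C_0>0$ such that on $\{|P|\le R_0\}$,
$$\min\Big(q,\ \rho',\ -\frac{q'}{|P|}\Big)\ge c_0,\qquad \max(\varphi,\ |\varphi+D\varphi|)\le C_0,\qquad |\nabla_z\varphi|\le C_0|z| .$$
Let $A=\max(1,\,8B^2R_0^2/c_0)$. Choose $\varepsilon>0$ with
$$\varepsilon Ah_1^2C_0\le c_0/2,\qquad 16B^2\varepsilon AC_0\le c_0^2 .$$
All these constants depend only on $N$ and $\bar J$.

For $\delta\in(0,1)$, define
$$\alpha(a)=h+a+\delta e^{-a},\qquad\gamma(a)=\varepsilon h^2(h+Aa),\qquad \Phi=2b\,(\alpha q-\gamma\varphi).$$
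The main term of $\Phi$ is $2(h+a)bq$. The $\delta$-term makes an inequality strict, and the $\gamma$-term produces the gain of order $h^3$. We will prove
$$F\le\Phi .\tag{5}$$

Our choices give $C_0\gamma\le c_0\alpha/2$. Together with (3), this yields
$$\Phi\ge b\alpha q\quad\text{and}\quad D\Phi\ge b\alpha\rho'\quad\text{everywhere},\tag{6}$$
$$|\nabla_z\Phi|\ge b\alpha c_0|z|\quad\text{when }|P|\le R_0 .\tag{7}$$

### Step 1. The barrier is a strict supersolution

We claim that for $b>0$,
$$\mathcal N:=\Delta_P\Phi+\frac1b\Big(\partial_a\Phi\;D\Phi-a|\nabla_z\Phi|^2\Big)<0 .\tag{8}$$
Since $\partial_a\Phi/b=2q-2(\delta e^{-a}q+\varepsilon Ah^2\varphi)$, we have
$$\mathcal N=L\Phi-2\big(\delta e^{-a}q+\varepsilon Ah^2\varphi\big)D\Phi-\frac ab|\nabla_z\Phi|^2 .$$
By (3) and Lemma 6,
$$L\Phi=-2\gamma L(b\varphi)\le16B^2\gamma\,b|z|^2\varphi .$$
By (6), the term $-2\delta e^{-a}q\,D\Phi$ is strictly negative. This proves (8) for $|P|\ge R_0$.

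For $|P|<R_0$, use (6), (7) and $\alpha\ge h$:
$$\begin{aligned}
\mathcal N/b&<16B^2\varepsilon h^2(h+Aa)|z|^2\varphi-2\varepsilon Ac_0h^3\varphi-ac_0^2h^2|z|^2\\
&=\varepsilon h^3\varphi\,\big(16B^2|z|^2-2Ac_0\big)+ah^2|z|^2\big(16B^2\varepsilon A\varphi-c_0^2\big)\ \le\ 0 .
\end{aligned}$$

### Step 2. A positive supremum of $F-\Phi$ is attained

Write $\Lambda=\ell+U$, where $\ell(X)=\log Z(|X|)$.

We first bound the contribution of $\ell$. We have $|X|=|P+a\omega|$ and $|Y|=|P-a\omega|$. Hence $\bar r:=(|X|+|Y|)/2\ge|P|$ and $|X|^2-|Y|^2=4ab\ge0$. Since $\rho$ is concave and $q$ is decreasing,
$$\ell(X)-\ell(Y)=\int_{|Y|}^{|X|}\rho\ \le\ (|X|-|Y|)\,\rho(\bar r)=2ab\,q(\bar r)\le2ab\,q(|P|).\tag{9}$$

Next, $e^{U(X)}$ is the average of $e^u$ under the density proportional to $e^{X\cdot\tau}$. Thus $\min u\le U\le\max u$. Also $U(X)-u(X/|X|)\to0$ as $|X|\to\infty$, uniformly in the direction. We claim that along any sequence of triples with $|P|\to\infty$,
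$$U(X)-U(Y)\le2hb\,q(|P|)+o(1).\tag{10}$$
Note that $bq(|P|)=b/|P|+o(1)$. By passing to subsequences, it suffices to treat two cases.

- If $z$ stays bounded, then $b/|P|\to1$. Now (10) follows from $\max u-\min u\le2h$.
- If $|z|\to\infty$, then $|X|,|Y|\to\infty$. The angle between $X$ and $Y$ is
$$\arctan\frac{a+b}{|z|}-\arctan\frac{a-b}{|z|}\le2\arctan\frac b{|z|}.$$
So the unit vectors $X/|X|$ and $Y/|Y|$ are at distance at most $2b/|P|$. Now (10) follows from $[u]\le h$.

Suppose $\sup(F-\Phi)>0$, and take a maximizing sequence. For $|P|\ge R_0$ we have $\Phi\ge2(a+h)bq$. So (9) and (10) force $P$ to stay bounded. Then $F\le2b$ and $\Phi\ge baq$ force $a$ to stay bounded. Hence the supremum is attained. At a maximizer $b>0$, because $F=\Phi=0$ when $b=0$.

### Step 3. There is no such maximizer

Let $p=\nabla\Lambda(X)$ and $p'=\nabla\Lambda(Y)$ at the maximizer. The subscript $\perp$ denotes projection onto $\omega^\perp$. Then
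$$\partial_aF=(p-p')\cdot\omega,\qquad\partial_bF=(p+p')\cdot\omega,\qquad\nabla_zF=(p-p')_\perp .$$

Take a unit vector $\omega'\perp\omega$. Rotate $\omega$ and $P$ together in the plane spanned by $\omega$ and $\omega'$. This preserves $a$, $b$ and $|z|$, hence $\Phi$. The points $X$ and $Y$ move with velocities $(a\pm b)\omega'-(z\cdot\omega')\omega$. The derivative of $F$ must vanish, so
$$b\,(p+p')\cdot\omega'+a\,(p-p')\cdot\omega'-(z\cdot\omega')\,\partial_aF=0 .$$
As $\omega'$ is arbitrary, $b\,(p+p')_\perp=z\,\partial_aF-a\nabla_zF$. Therefore
$$|p|^2-|p'|^2=\partial_aF\,\partial_bF+\nabla_zF\cdot(p+p')_\perp=\frac1b\Big(\partial_aF\;DF-a|\nabla_zF|^2\Big).$$

For fixed $a$ and $\omega$, the maps $P\mapsto X$ and $P\mapsto Y$ are isometries. So (4) gives $\Delta_PF=|p'|^2-|p|^2$, and hence
$$\Delta_PF+\frac1b\Big(\partial_aF\;DF-a|\nabla_zF|^2\Big)=0 .\tag{11}$$

At the maximizer we also have
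$$\nabla_PF=\nabla_P\Phi,\qquad\Delta_PF\le\Delta_P\Phi,\qquad\partial_aF\le\partial_a\Phi .$$
The last inequality holds even when $a=0$, because $a$ can be increased. Since $DF=D\Phi>0$ by (6), equation (11) gives $\mathcal N\ge0$. This contradicts (8), and (5) is proved.

### Conclusion

Given $x\ne y$ in $S$, take $a=0$, $\omega=(x-y)/|x-y|$ and $P=Jx$. Then $X=Jx$, $Y=Jy$, $2b=J|x-y|$ and $\varphi(P)\ge1$. Let $\delta\downarrow0$ in (5) and use $J\ge\rho(J)$:
$$\frac{\Lambda(Jx)-\Lambda(Jy)}{|x-y|}\le\rho(J)h-\varepsilon Jh^3\le\rho(J)h\,(1-\varepsilon h^2)\le\frac{\rho(J)h}{\sqrt{1+\varepsilon h^2}} .$$
The theorem follows with $\kappa=\min(1,\varepsilon,3/h_1^2)$. ∎

## 4. Proof of Theorem 2

Integrating out spins from the leaves shows that the density of $\sigma_o$ is proportional to $f_o$, where
$$f_v(\sigma)=e^{H_v\cdot\sigma}\prod_{v\to w}K_{J_w}f_w(\sigma).\tag{12}$$

### Upper bound

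Let $x_v=\sqrt\kappa\,[\log f_v]$. Theorem 4 and $\kappa\le1$ give $x_v\le|H_v|+\sum_{v\to w}\rho_wg(x_w)$. By induction,
$$[\log f_v]\le\kappa^{-1/2}c_v .\tag{13}$$
For any $\omega\in S$, pair each $\sigma$ with its reflection $\sigma'$ in $\omega^\perp$. Since $|\sigma-\sigma'|\le2$,
$$\frac{|f_o(\sigma)-f_o(\sigma')|}{f_o(\sigma)+f_o(\sigma')}\le\tanh[\log f_o].$$
Hence $\langle\sigma_o\cdot\omega\rangle\le\tanh(\kappa^{-1/2}c_o)\le\kappa^{-1/2}\tanh c_o$.

### Lower bound

Suppose all fields point along $\omega$. Then each $f_v$ is a function of $t=\sigma\cdot\omega$.

Let $\mathcal A$ be the class of strictly positive functions on $[-1,1]$ given by power series with nonnegative, summable coefficients. It contains $e^{ht}$ for $h\ge0$ and is closed under products.

It is also closed under $K_J$. Indeed,
$$Z(J)\,K_J(e^{\lambda t})=Z\big(\sqrt{J^2+\lambda^2+2J\lambda t}\,\big),$$
and $Z(\sqrt x)$ is entire with nonnegative coefficients. Comparing powers of $\lambda$ shows that $K_J(t^k)$ is a polynomial with nonnegative coefficients. Their sum is its value at $t=1$, which is at most $1$.

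For $f\in\mathcal A$, let $f^{\rm ev}$ and $f^{\rm od}$ be its even and odd parts. On $[0,1]$, the function $f^{\rm ev}$ is nondecreasing and $0\le f^{\rm od}<f^{\rm ev}$. Say that $f$ has *strength* $y\ge0$ if
$$f^{\rm od}(t)\ge t\,\tanh(y)\,f^{\rm ev}(t)\qquad(0\le t\le1).$$

**(i)** *The function $e^{ht}$ has strength $h$.* This is the inequality $\tanh(ht)\ge t\tanh h$.

**(ii)** *Strengths add under products.* If two functions have odd-to-even ratios $r_1,r_2$, their product has ratio $(r_1+r_2)/(1+r_1r_2)$. This is increasing in each $r_i\in[0,1)$. With $\vartheta_i=\tanh y_i$, it is therefore at least
$$\frac{t(\vartheta_1+\vartheta_2)}{1+t^2\vartheta_1\vartheta_2}\ge t\tanh(y_1+y_2).$$

**(iii)** *If $f$ has strength $y$, then $K_Jf$ has strength $\operatorname{artanh}(\rho(J)\tanh y)$.* Fix $\sigma$ with $t=\sigma\cdot\omega\ge0$. Let $\tau$ have density $e^{J\sigma\cdot\tau}/Z(J)$, and put $s=|\tau\cdot\omega|$. Given $s$, the sign of $\tau\cdot\omega$ has mean $\tanh(Jts)$. Nondecreasing functions of $s$ are nonnegatively correlated (Chebyshev's inequality). Hence
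$$\begin{aligned}
(K_Jf)^{\rm od}(t)&=\mathbb E\big[f^{\rm od}(s)\tanh(Jts)\big]\ \ge\ \tanh(y)\,\mathbb E\big[f^{\rm ev}(s)\,s\tanh(Jts)\big]\\
&\ge\tanh(y)\,\mathbb E[f^{\rm ev}(s)]\;\mathbb E[\tau\cdot\omega]\ =\ \tanh(y)\,(K_Jf)^{\rm ev}(t)\,\rho(J)\,t .
\end{aligned}$$

By (12) and (i)–(iii), $f_v$ has strength $y_v$, where
$$y_v=|H_v|+\sum_{v\to w}\operatorname{artanh}(\rho_w\tanh y_w).$$
This is Lyons' Ising recursion, so $m_{\rm Is}=\tanh y_o$. Chebyshev's inequality again gives
$$\langle\sigma_o\cdot\omega\rangle=\frac{\int t f_o^{\rm od}(t)\,d\sigma}{\int f_o^{\rm ev}(t)\,d\sigma}\ \ge\ m_{\rm Is}\frac{\int t^2f_o^{\rm ev}(t)\,d\sigma}{\int f_o^{\rm ev}(t)\,d\sigma}\ \ge\ \frac{m_{\rm Is}}N .$$
Finally, $\operatorname{artanh}(\rho_w\tanh y)\ge\rho_w\tanh y=\rho_wg(\sinh y)\ge\rho_wg(y)$. So $y_v\ge c_v$ by induction. ∎

## 5. Infinite trees

### The capacity recursion

Define $\operatorname{Cap}(\Pi)$ as in (1), using unit flows that stop at $\Pi$. Restricting flows shows that $\operatorname{Cap}(\Pi)\ge\operatorname{Cap}(T)$ and that $\operatorname{Cap}(\Pi_n)$ is nonincreasing. Its limit is $\operatorname{Cap}(T)$: take a pointwise convergent subsequence of minimizing flows and apply Fatou's lemma.

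As in [14, 3], $\operatorname{Cap}(\Pi)=k_o$, where
$$k_v=\infty\ \text{ on }\Pi,\qquad k_v=\sum_{v\to w}\rho_w\,g(k_w)\ \text{ for }v\text{ inside }\Pi.\tag{14}$$
To check this, let $k_v^{-2}$ be the minimal energy for the subtree rooted at $v$. Split a unit flow among the children of $v$ in proportions $\theta_w$. Hölder's inequality gives
$$k_v^{-2}=\min_{\sum\theta_w=1}\ \sum_w\theta_w^3\,\rho_w^{-2}(1+k_w^{-2})=\Big(\sum_w\rho_wg(k_w)\Big)^{-2}.$$
Branches that do not reach $\Pi$ carry no flow and have $k_w=0$.

### Proof of Theorem 1

Take a boundary condition $\xi\in S^\Pi$, with boundary couplings multiplied by $t\in(0,1]$. It acts on the finite tree inside $\Pi$ through the fields
$$H_v=t\sum_{v\to w,\ w\in\Pi}J_w\xi_w .$$
Let $Q=1/q(\bar J)\ge1$, so that $\rho_w\le J_w\le Q\rho_w$. Concavity gives $g(tx)\ge tg(x)$ and $g(Qx)\le Qg(x)$.

Now compare (2) with (14) by induction. We get $c_v\le Qk_v$ for every $\xi$, and $c_v\ge tk_v$ for $\xi\equiv\omega$. By (13) and Theorem 2, with $C'=Q\kappa^{-1/2}$,
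$$[\log f_v]\le C'k_v\quad\text{and}\quad|\langle\sigma_o\rangle|\le C'\tanh\operatorname{Cap}(\Pi)\qquad\text{for every }\xi,\tag{15}$$
$$\langle\sigma_o\cdot\omega\rangle\ge N^{-1}\tanh\big(t\operatorname{Cap}(\Pi)\big)\qquad\text{for }\xi\equiv\omega .\tag{16}$$

*Suppose $\operatorname{Cap}(T)>0$.* Then (16) gives statement 2. It also gives statement 3, because $\langle\sigma_o\cdot\omega\rangle$ is at most the supremum distance between the root density and $1$. A subsequential limit of the plus measures is a Gibbs measure with $\langle\sigma_o\rangle\ne0$. Rotating it gives other Gibbs measures, so statement 1 holds.

*Suppose $\operatorname{Cap}(T)=0$.* Take $\Pi=\Pi_n$ and let $n\to\infty$. Then $k_o\to0$, so statements 2 and 3 fail by (15). Since $k_v\ge\rho_wg(k_w)$ whenever $v\to w$, we have $k_v\to0$ for every fixed $v$.

Fix $m<n$. The law of the spins up to level $m$ is the free-boundary measure reweighted by $\prod_{|v|=m}f_v(\sigma_v)$. By (15), it converges in total variation to the free-boundary measure as $n\to\infty$, uniformly in $\xi$. The marginal of any Gibbs measure is an average of these laws over $\xi$. So all Gibbs measures agree up to level $m$, for every $m$, and statement 1 fails.

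*Constant $J$.* Write $\rho=\rho(J)$. From (14) and $g(x)\le\min(x,1)$ we get $\operatorname{Cap}(T)\le\sum_{v\in\Pi}\rho^{|v|}$ for every cutset. Hence $\operatorname{Cap}(T)=0$ if $\operatorname{br}(T)\rho<1$.

If instead $1/\rho<\lambda<\operatorname{br}(T)$, the max-flow min-cut theorem gives a unit flow with $\theta(v)\le C\lambda^{-|v|}$ (see [11]). Its energy is at most $C^2\sum_n(\rho\lambda)^{-2n}<\infty$, so $\operatorname{Cap}(T)>0$. ∎

### Consequences for constant coupling

**Spherically symmetric trees.** By convexity the uniform flow is optimal, so
$$\operatorname{Cap}(\Pi_n)^{-2}=\sum_{j=1}^n\big(\rho^j|\Pi_j|\big)^{-2}.$$
The Gibbs measure is unique exactly when this series diverges. If $|\Pi_n|\asymp\rho^{-n}n^\alpha$, this means $\alpha\le1/2$.

**The $d$-ary tree, $d\ge2$.** The critical coupling is given by $d\rho(J_c)=1$, and the Gibbs measure is unique at $J_c$. By (15) and (16), the root magnetization at $J_c$ with plus boundary condition on $\Pi_n$ is of order $n^{-1/2}$. For $J>J_c$ we have $\operatorname{Cap}(T)^2=(d\rho)^2-1$. So the root magnetization of any limit of plus measures is of order $(J-J_c)^{1/2}$ as $J\downarrow J_c$.

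**Galton–Watson trees with mean $\nu<\infty$.** Give finite trees capacity zero, and let $x_n=\mathbb E\,g(\operatorname{Cap}(\Pi_n))$. By (14) and Jensen's inequality, $x_{n+1}\le g(\nu\rho\,x_n)$. So $x_n\to0$ if $\nu\rho\le1$. On the other hand, Lyons [11] proved that $\operatorname{br}(T)=\nu$ almost surely on survival when $\nu>1$. Therefore
$$\operatorname{Cap}(T)=0\text{ a.s. if }\nu\rho\le1,\qquad\operatorname{Cap}(T)>0\text{ a.s. on survival if }\nu\rho>1.\tag{17}$$

**Sparse fields.** For aligned fields, Theorem 2 makes the $O(N)$ and Ising root magnetizations comparable up to constants, on every finite tree. Multiplying all fields by a constant changes $c_o$ by at most that factor. So the sparse-field criterion of [3] carries over to every $N$, with $\rho(J)$ in place of $\tanh\beta$.

## 6. Sparse random graphs

The supercritical half of Theorem 3 needs an Ising comparison that allows cycles. Its proof uses positivity of monomials, as in the usual proof of the first Griffiths inequality.

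**Lemma 7.** For every finite graph $G=(V,E)$,
$$Z_G(J)\ \ge\ Z(J)^{|E|}\sum_{A\subseteq E\text{ even}}\rho(J)^{|A|},$$
where "even" means that every vertex has even degree in $A$.

*Proof.* Let $C_j(\sigma\cdot\tau)$ be the reproducing kernel of the spherical harmonics of degree $j$. Thus $C_0=1$ and $C_1(t)=Nt$. The kernel $e^{J\sigma\cdot\tau}$ is continuous, invariant and positive definite. By Mercer's theorem it has a uniformly convergent expansion
$$e^{Jt}=Z(J)(1+N\rho t)+\sum_{j\ge2}a_jC_j(t),\qquad a_j\ge0 .$$
We show that replacing the edge weights by $Z(J)(1+N\rho\,\sigma_u\cdot\sigma_v)$, one edge at a time, never increases the integral. Let $W$ be the product of the current weights on all edges other than $uv$. It suffices to prove that $\int W\,C_j(\sigma_u\cdot\sigma_v)\ge0$.

Put $\zeta(\sigma)=\sigma^1+i\sigma^2$. The function $\zeta^j$ is a harmonic of degree $j$, and these harmonics form an irreducible representation of $O(N)$. By Schur orthogonality, the average of $\zeta(\Gamma\sigma)^j\,\overline{\zeta(\Gamma\tau)}^{\,j}$ over $\Gamma\in O(N)$ is a positive multiple of $C_j(\sigma\cdot\tau)$. Since $W$ is $O(N)$-invariant, our integral is a positive multiple of $\int W\zeta_u^j\bar\zeta_v^{\,j}$.

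For any two vertices $x,y$,
$$\sigma_x\cdot\sigma_y=\tfrac12(\zeta_x\bar\zeta_y+\bar\zeta_x\zeta_y)+\sum_{k\ge3}\sigma_x^k\sigma_y^k .$$
So $W\zeta_u^j\bar\zeta_v^{\,j}$ is an absolutely convergent series with nonnegative coefficients in the variables $\zeta_x$, $\bar\zeta_x$ and $\sigma_x^k$ ($k\ge3$). Each monomial either integrates to zero by symmetry or is pointwise nonnegative. This proves the claim.

Monomials in the real coordinates also have nonnegative integrals, so we may discard all coordinates but the first:
$$\frac{Z_G(J)}{Z(J)^{|E|}}\ge\int\prod_{uv\in E}(1+N\rho\,\sigma_u^1\sigma_v^1)=\sum_{A\text{ even}}\rho^{|A|}\prod_v\int_S(N(\sigma^1)^2)^{\deg_A(v)/2}\,d\sigma .$$
Each of the last integrals is at least $1$, by Jensen's inequality. ∎

### Proof of Theorem 3(a)

We integrate edge energies in the coupling, as Dembo and Montanari [5] did for the Ising model.

*The case $\nu\rho(J)\le1$.* We have $\psi_n(0)=0$. For $J'\le J$, the derivative $\psi_n'(J')$ is the average over edges $uv$ of $\langle\sigma_u\cdot\sigma_v\rangle-\rho(J')$.

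Suppose the $r$-neighbourhood of $uv$ is a tree, and condition on all spins at distance at least $r$ from $uv$. The pair $(\sigma_u,\sigma_v)$ then has density proportional to $e^{J'\sigma_u\cdot\sigma_v}f_u(\sigma_u)f_v(\sigma_v)$. By (15), $[\log f_u]$ and $[\log f_v]$ are at most $C'$ times the depth-$r$ capacities on the two sides of the edge.

For a uniform edge, these capacities tend to zero in probability as $n\to\infty$ and then $r\to\infty$, by (17). Hence $\psi_n'(J')\to0$. Bounded convergence gives $\psi_n(J)\to0$.

*The case $\nu\rho(J)>1$.* Delete isolated vertices, so that $|V_n|\le2|E_n|$. For $H\ge0$, let
$$I_n(\beta,H)=\frac1{|E_n|}\log\Big(2^{-|V_n|}\sum_{s\in\{\pm1\}^{V_n}}e^{\beta\sum_{uv}s_us_v+H\sum_vs_v}\Big)-\log\cosh\beta .$$
The high-temperature expansion gives
$$I_n(\beta,0)=|E_n|^{-1}\log\sum_{A\text{ even}}(\tanh\beta)^{|A|}\ge0 .$$
Also $|I_n(\beta,H)-I_n(\beta,0)|\le2H$.

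Define $\beta_1$ by $\tanh\beta_1=\rho(J)$. Choose $\beta_0<\beta_1$ such that $\vartheta_0=\tanh\beta_0$ satisfies $\nu\vartheta_0>1$. By Lemma 7,
$$\psi_n(J)\ge I_n(\beta_1,0)\ge\int_{\beta_0}^{\beta_1}\partial_\beta I_n(\beta,H)\,d\beta-4H .\tag{18}$$

Fix $H>0$ and $\beta\in[\beta_0,\beta_1]$, and put $\vartheta=\tanh\beta$. The integrand is the edge average of $\langle s_us_v\rangle-\vartheta$. By the Griffiths–Kelly–Sherman inequalities [6, 7], deleting edges or nonnegative fields cannot increase $\langle s_us_v\rangle$. So every term is nonnegative. Moreover, if the $r$-neighbourhood of $uv$ is a tree, then
$$\langle s_us_v\rangle-\vartheta\ \ge\ \frac{\vartheta+m_um_v}{1+\vartheta m_um_v}-\vartheta\ \ge\ (1-\rho(J))\,m_um_v .$$
Here $m_u$ and $m_v$ are the Ising root magnetizations of the two depth-$r$ trees, with field $H$ and free boundary.

By the last paragraph of Section 4, $m_u\ge\tanh c_u^{(r)}$, and likewise for $v$. Here $c^{(r)}$ solves (2) on the depth-$r$ tree with $|H_x|=H$ and with every $\rho_w$ replaced by $\vartheta_0$.

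On the limiting Galton–Watson tree, $c^{(r)}$ increases as $r\to\infty$ to a solution of
$$c_x=H+\vartheta_0\sum_{x\to w}g(c_w).$$
Let $k_x$ be the capacity of the subtree at $x$, again with parameter $\vartheta_0$. By (14), $k_x=\vartheta_0\sum_{x\to w}g(k_w)$.

We claim that $c_x\ge k_x$ for all $x$. Let $t$ be the largest number in $[0,1]$ such that $g(c_x)\ge t\,g(k_x)$ for all $x$. Then $c_x\ge H+tk_x$. Suppose $t<1$. The continuous function $y\mapsto g(H+ty)/g(y)$ exceeds $t$ on $(0,\infty)$, and so do its limits at $0$ and $\infty$. Its infimum therefore exceeds $t$, which contradicts the maximality of $t$. So $t=1$, and the claim follows.

Letting $n\to\infty$ and then $r\to\infty$, we obtain
$$\liminf_n\partial_\beta I_n(\beta,H)\ge(1-\rho(J))\,(\mathbb E\tanh k_o)^2 .$$
This bound does not depend on $H$. It is positive by (17), whose proof applies to any parameter in $(0,1)$. Apply Fatou's lemma in (18) and let $H\downarrow0$. This proves (a), with
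$$\eta=(\beta_1-\beta_0)(1-\rho(J))(\mathbb E\tanh k_o)^2 .\qquad∎$$

### Proof of Theorem 3(b)

*The case $\nu\rho(J)\le1$.* Suppose the $r$-ball around $u$ is a tree and $v$ lies outside it. Conditioning on the spins at distance at least $r$ from $u$ and applying (15) gives
$$|\langle\sigma_u\cdot\sigma_v\rangle|\le C'\tanh\operatorname{Cap}(\Pi_r).$$
The ball around a uniform vertex converges in law to a Poisson$(\nu)$ Galton–Watson tree cut at depth $r$. Average over $u$ and $v$, let $n\to\infty$, and then let $r\to\infty$. By (17), $\mathbb EM_n\to0$.

*The case $\nu\rho(J)>1$.* Local convergence holds in probability, so we may apply (a) along almost surely convergent subsequences. With $m=|E_n|$, it follows that with probability tending to one,
$$Z_{G_n}(J)\ge Z(J)^me^{3\eta m/4}.$$

Let $\Theta(\sigma)$ be the average of $e^{J\sigma_u\cdot\sigma_v}$ over all pairs $u\ne v$. Given $m$, the edge set is a uniform $m$-subset of these pairs. By Maclaurin's inequality, the expected Gibbs weight of a fixed configuration $\sigma$ is at most $\Theta(\sigma)^m$.

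By Markov's inequality, the configurations with $\Theta\le Z(J)e^{\eta/4}$ therefore have total weight at most $Z(J)^me^{\eta m/2}$, with probability tending to one. Their Gibbs probability is then at most $e^{-\eta m/4}$. Hence, with probability tending to one,
$$\langle\Theta\rangle\ge Z(J)e^{\eta/8}.\tag{19}$$

It remains to convert (19) into a bound on $M_n$. By rotation invariance, $(\sigma_u,\sigma_v)$ has a density of the form $p(\sigma_u\cdot\sigma_v)$. We show that $p$ is nondecreasing, using Wolff's embedded Ising spins [16].

Suppose $x\cdot y>x\cdot y'$, and put $\omega=(y-y')/|y-y'|$. Then $x\cdot\omega>0$ and $y\cdot\omega>0$, and $y'$ is the reflection of $y$ in $\omega^\perp$. Fix $\sigma_u=x$, and fix the projections of all spins onto $\omega^\perp$. The signs of the $\omega$-components then form a ferromagnetic Ising model with a plus at $u$. By the first Griffiths inequality, a plus at $v$ has at least the weight of a minus. Integrating over the projections at the other vertices gives $p(x\cdot y)\ge p(x\cdot y')$.

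The function $t\mapsto Je^Jt-e^{Jt}$ is also nondecreasing on $[-1,1]$. For independent uniform spins, its mean at $t=\sigma_u\cdot\sigma_v$ is $-Z(J)$. Chebyshev's inequality gives
$$Je^J\langle\sigma_u\cdot\sigma_v\rangle\ge\langle e^{J\sigma_u\cdot\sigma_v}\rangle-Z(J).$$
Averaging over pairs and using (19) bounds $M_n$ below by a positive constant, with probability tending to one. ∎
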